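\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\gs}{\mathfrak S}
\newcommand{\E}{\mathbb E}
\newcommand{\bj}{\boldsymbol j}
\newcommand{\ba}{\boldsymbol a}

\begin{document}
\title[Correlations of longer divisor sums]{Higher Correlations of Divisor Sums Related to Primes: Longer Divisor Sums}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We obtain a power saving in the error term $O(R^k)$ for the $k$-fold correlations of the truncated divisor sum $\Lambda_R(n)$, for every $k$ and any shifts that are not all equal. This carries the correlations past $R=N^{1/k}$, and it holds for divisor sums with arbitrary coefficients. We also evaluate the third moment of $\Lambda_R(n)$ for all $R\le N$, showing that the formula of Goldston and Y{\i}ld{\i}r{\i}m ends at $R=N^{2/3}$, and we give an application to the sieve bound for prime tuples.
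\end{abstract}

\maketitle

\section{Introduction}

Goldston and Y{\i}ld{\i}r{\i}m \cite{GY1} model the von Mangoldt function $\Lambda(n)$ by
\begin{equation}
\Lambda_R(n)=\sum_{d\mid n,\ d\le R}\mu(d)\log (R/d)\qquad (n\ge1),
\end{equation}
and study the correlations
\begin{equation}
\mathcal S_k(N,\bj,\ba)=\sum_{n=1}^N\Lambda_R(n+j_1)^{a_1}\cdots\Lambda_R(n+j_r)^{a_r}.
\end{equation}
Here the shifts $j_i$ are distinct integers and the $a_i$ are positive integers with sum $k$. After translating $n$ we may take $j_i\ge0$. The summand is periodic in $n$, and we write $T_k(\bj,\ba)$ for its mean value, which depends on $R$ but not on $N$. Counting the integers in each residue class gives
\begin{equation}\label{triv}
\mathcal S_k(N,\bj,\ba)=NT_k(\bj,\ba)+O(R^k).
\end{equation}
The main theorem of \cite{GY1} combines \eqref{triv} with the evaluation, for $k\le3$, $\max j_i\ll R^\epsilon$ and $R\to\infty$,
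\begin{equation}\label{main}
T_k(\bj,\ba)=\big(\mathcal C_k(\ba)\gs(\bj)+o(1)\big)(\log R)^{k-r},\qquad
\gs(\bj)=\prod_p\Big(1-\frac1p\Big)^{-r}\Big(1-\frac{\nu_p(\bj)}p\Big).
\end{equation}
Here $\nu_p(\bj)$ counts the classes modulo $p$ containing a shift, $\mathcal C_3(3)=3/4$, and the other constants equal $1$. By \cite[Proposition 1]{GY2}, \eqref{main} also holds for every $k$, with $\mathcal C_k(\ba)=1$, if all $a_i\le2$.

The error term in \eqref{triv} confines these results to $R^k$ at most about $N$, and it is retained in the later papers \cite{GY2,GY3}. In \cite{GY1} the authors express the belief that it can be improved, and report an unpublished power saving when $k=2$. Graham \cite{Gr} had evaluated the second moment for all $R\le N$. With two distinct shifts the problem leads to bilinear forms in Kloosterman fractions. Duke, Friedlander and Iwaniec \cite{DFI} obtained a power saving for these forms, since improved by Bettin and Chandee \cite{BC}, Dong, Robles and Zeindler \cite{DRZ}, and Pascadi \cite{Pa}. With three or more distinct shifts we know of no earlier power saving. The closest work is that of Dartyge and Martin \cite{DM}, who treat the corresponding exponential sums with all coefficients equal to $1$ and save a power of a logarithm.

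Our main result allows any number of shifts.

\begin{theorem}\label{T1}
Let $k\ge r\ge2$ and $\delta=2^{-6(r+1)^2}/k$. For $R\ge2$ and distinct shifts $0\le j_i\le N$ we have
\begin{equation}
\mathcal S_k(N,\bj,\ba)=NT_k(\bj,\ba)+O_k\big((N+R^k)^{1-\delta}\big).
\end{equation}
\end{theorem}

When $R^k\le N^{1+\delta}$ the error is $O(N^{1-\delta^2})$, so \eqref{main} gives the following.

\begin{corollary}\label{C1}
Let $r\ge2$, and suppose that $k\le3$ or that all $a_i\le2$. If $\max j_i\ll R^\epsilon$ and $N^\epsilon\le R\le N^{(1+\delta)/k}$, then
\begin{equation}\label{asym}
\mathcal S_k(N,\bj,\ba)=\big(\mathcal C_k(\ba)\gs(\bj)+o(1)\big)N(\log R)^{k-r}.
\end{equation}
\end{corollary}

In particular the triple correlation with three distinct shifts is evaluated for $R$ up to a power of $N$ larger than $N^{1/3}$. The exponent $\delta$ is very small and has not been optimized; for $r=2$ the methods cited above give much larger savings. We state Theorem \ref{T1} with the exact mean $T_k$ because the shape of \eqref{main} does not persist for all $\ba$. Granville, Koukoulopoulos and Maynard \cite[Theorem 1.3]{GKM} show, for example, that $T_6$ has order $(\log R)^{14}$ when $\ba=(6)$.

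It is natural to ask whether \eqref{asym} holds for all $R\le N$. For $r\ge2$ we are far from deciding this. Since $\Lambda_N(n)=\Lambda(n)$ for $1<n\le N$, the endpoint contains the Hardy--Littlewood conjecture. For $r=1$ and $k=3$ the answer is no, and we find the correct formula in the whole range. We write $T_k$ for $T_k((0),(k))$.

\begin{theorem}\label{T2}
Let $k\ge2$ and $A,\epsilon>0$ be fixed. For $2\le R\le N^{2/k-\epsilon}$ we have
\begin{equation}\label{mom}
\sum_{n\le N}\Lambda_R(n)^k=NT_k+O\big(N(\log N)^{-A}\big).
\end{equation}
Uniformly for $2\le R\le N$ we have
\begin{equation}\label{cube}
\sum_{n\le N}\Lambda_R(n)^3=\frac34N\log^2R+\frac14N\log_+^2\frac{R^3}{N^2}+O\big(N\log N(\log\log N)^{18}\big).
\end{equation}
\end{theorem}

Thus the constant $3/4$ is correct up to $R=N^{2/3}$, and for no larger power of $N$. Formula \eqref{cube} is the analogue of Graham's theorem for the third moment.

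The proof of Theorem \ref{T1} does not use the M\"obius function, and it applies to all sieve weights of product type.

\begin{theorem}\label{T3}
Let $r\ge2$, $0<\kappa<1$, $B\ge0$ and $\delta=\kappa2^{-6(r+1)^2}$. Let $X\ge N$, let $0\le j_i\le X$ be distinct integers, and suppose that
\begin{equation}
D_1\cdots D_r\le X,\qquad 1\le D_i\le X^{1-\kappa},\qquad |\lambda_i(d)|\le(\tau(d)\log X)^B.
\end{equation}
Then, with $\mathcal T$ the mean value of the summand on the left,
\begin{equation}\label{gen}
\sum_{n\le N}\ \prod_{i=1}^r\Big(\sum_{d\mid n+j_i,\ d\le D_i}\lambda_i(d)\Big)=N\mathcal T+O_{r,\kappa,B}(X^{1-\delta}).
\end{equation}
\end{theorem}

We deduce this from a multilinear form of the theorem of \cite{DFI}. Given integers $c_1,\dots,c_r$ and pairwise coprime positive integers $d_1,\dots,d_r$ with product $d$, put
\begin{equation}
K(d_1,\dots,d_r)=e\Big(\sum_{i=1}^rc_i\frac{\overline{d/d_i}}{d_i}\Big).
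\end{equation}
Put $K=0$ if the $d_i$ are not pairwise coprime.

\begin{theorem}\label{T4}
Let $r\ge2$ and $\eta=2^{-5r^2}$. Let $D_1\ge\dots\ge D_r$ be positive integers with product $P$. Suppose that $c_1\ne c_2$, and that $|c_i|\le PD_2^{\eta}$ for all $i$. Then for any coefficients with $|\alpha_i(d)|\le1$,
\begin{equation}\label{klo}
\sum_{d_1\sim D_1}\cdots\sum_{d_r\sim D_r}\alpha_1(d_1)\cdots\alpha_r(d_r)K(d_1,\dots,d_r)\ll_{r,\epsilon}P^{1+\epsilon}D_2^{-\eta}.
\end{equation}
\end{theorem}

The difficult case is that of equal ranges. We remove the coefficients by Cauchy's inequality and then sum along lines $d_i+t\ell_i$. On such a line the phase is essentially a rational function of $t$ whose moduli are the fixed determinants $\ell_id_j-\ell_jd_i$. If these factor suitably, the $q$-van der Corput method of Heath-Brown \cite{HB1} and Graham and Ringrose \cite{GR} gives cancellation. Heath-Brown \cite{HB2} used reciprocity and this method together in his work on $n^3+2$, where it was enough to restrict to moduli that factor. Here no terms may be discarded. The additional idea is to average over the direction of the line. A variance computation, of the kind introduced by Tur\'an, shows that almost every point lies on the expected number of lines whose determinants all factor.

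As an application we improve the bound
\[
\sum_{n\le N}\Lambda(n+j_1)\cdots\Lambda(n+j_r)\le(2^rr!+o(1))\gs(\bj)N
\]
of Selberg's sieve \cite[Theorem 5.7]{HR}, which is used in Section 12 of \cite{GY1}.

\begin{theorem}\label{T5}
Let $r\ge2$, and fix $\bj$ with $\gs(\bj)\ne0$. As $N\to\infty$,
\begin{equation}
\sum_{n\le N}\Lambda(n+j_1)\cdots\Lambda(n+j_r)\le\Big(\frac{2^rr!}{1+2^{-13(r+1)^2}}+o(1)\Big)\gs(\bj)N.
\end{equation}
\end{theorem}

The Bombieri--Vinogradov theorem gives the constant $4^{r-1}(r-1)!$, which is better for $r\le3$ but exceeds $2^rr!$ for $r\ge5$. For large $r$ we know of no earlier improvement on $2^rr!$.

Theorem \ref{T2} is proved in Sections 7 and 8, which do not depend on Sections 3--6.

\bigskip
\textit{Notation.} The integer $N$ is large, $p$ is a prime, and $\epsilon>0$ is arbitrarily small and need not be the same at each occurrence. We write $e(x)=e^{2\pi ix}$ and $\log_+x=\max(\log x,0)$, and $d\sim D$ means $D\le d<2D$. In a fraction, $\overline a$ is the inverse of $a$ modulo the denominator. The functions $\tau$ and $\omega$ count divisors and prime factors. The symbol $\E$ denotes an average over the stated finite ranges. The bracket $[\,\cdot\,]$ around a statement is $1$ if it is true and $0$ otherwise. Implied constants may depend on $k,r,A,\epsilon$.

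\section{Lemmas}

We quote three known estimates. The first is Weil's bound \cite{We,MM}: if $f(t)=\sum_ym_y/(t+y)\in\mathbb F_p(t)$ has at least one and at most $J$ poles, then the sum of $e(f(t)/p)$ over the other $t\in\mathbb F_p$ is $O_J(\sqrt p)$.

The second is Vaaler's approximation \cite{Va}: for an integer $H\ge1$ there are $a_h\ll1/|h|$ and $b_h\ll1/H$ such that, for all real $x$,
\begin{equation}\label{vaaler}
\Big|\{x\}-\frac12-\sum_{0<|h|\le H}a_he(hx)\Big|\le\sum_{|h|\le H}b_he(hx).
\end{equation}

The third consists of two standard forms of the prime number theorem (for the first, see \cite[Section 2]{GY1}). There is a $c>0$ such that, for $x,m\ge1$ and fixed $l\ge0$,
\begin{gather}
\sum_{a\le x,\ (a,m)=1}\frac{\mu(a)}a\ll4^{\omega(m)}e^{-c\sqrt{\log x}},\label{pnt1}\\
\sum_{a\le x}\frac{\mu(a)(-\log a)^l}a=(1/\zeta)^{(l)}(1)+O\big(e^{-c\sqrt{\log x}}\big).\label{pnt2}
\end{gather}

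Our first lemma is a version of the $q$-van der Corput method of \cite{HB1,GR}.

\begin{lemma}\label{L1}
Let $q$ be squarefree, let $(a\ell,q)=1$, let $b$ be an integer, and put
\[
f_0(t)=[(\ell t+b,q)=1]\,e\big(a\,\overline{\ell t+b}/q\big).
\]
For $1\le i\le s$ let $f_i$ be a function on $\mathbb Z$ with $|f_i|\le1$ and period $n_i\le n$, where $(n_i,q)=1$. Then for positive integers $T$ and $H$,
\begin{equation}
\big|\E_{1\le t\le T}f_0(t)f_1(t)\cdots f_s(t)\big|^{2^s}\ll_s\frac{Hn+q}T+\frac1H+q^{-1/3}.
\end{equation}
\end{lemma}

The next lemma describes $K$ along a line.

\begin{lemma}\label{L2}
Let $2\le u\le r$. Let $d_1,\dots,d_r$ and $\ell_1,\dots,\ell_u$ be positive integers with $(d_i,\ell_i)=1$ for $i\le u$. Put $\ell_i=0$ for $i>u$, and $d_i(t)=d_i+t\ell_i$. Suppose that $d_{u+1},\dots,d_r$ are pairwise coprime with product $V$, and that $w_{ij}=\ell_id_j-\ell_jd_i$ is non-zero for distinct $i,j\le u$. Let
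\[
W_i=V\prod_{j\le u,\ j\ne i}w_{ij},\qquad W=V\prod_{i<j\le u}|w_{ij}|.
\]
For each $p^b\,\|\,W$ there is a function $f_p$ of period $p^b$, with $|f_p|\le1$, such that for integers $t\ge0$
\begin{equation}\label{line}
K(d_1(t),\dots,d_r(t))=e\Big(\sum_{i\le u}\frac{c_i\ell_i^{u-1}}{W_id_i(t)}\Big)\prod_{p\mid W}f_p(t).
\end{equation}
If $q$ is a prime with $q\mid w_{12}$, $q^2\nmid W$ and $q\nmid\ell_1\ell_2(c_1-c_2)$, then $f_q(t)=[q\nmid d_1(t)]\,e(a\,\overline{d_1(t)}/q)$ for some $a$ coprime to $q$.
\end{lemma}

The last lemma supplies the directions. Let $M$ be a finite ordered set, and let $\mathcal P$ be the set of pairs $\chi=\{v,v'\}\subseteq M$ with $v<v'$. For vectors $x$ and $\ell$ indexed by $M$, put $w_\chi=\ell_vx_{v'}-\ell_{v'}x_v$. Given pairwise disjoint non-empty sets $\mathcal Q_\chi$ of primes in $[Q,2Q)$, define
\begin{equation}\label{weight}
\sigma_\chi=\sum_{q\in\mathcal Q_\chi}\frac1q,\qquad
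\rho_\ell(x)=\prod_{\chi\in\mathcal P}\Big(\frac1{\sigma_\chi}\sum_{q\in\mathcal Q_\chi}[\,q\mid w_\chi\,]\Big).
\end{equation}
The weight $\rho_\ell$ is constant along each line $x+t\ell$.

\begin{lemma}\label{L3}
For $v\in M$, let $x_v$ run over an interval of at least $D$ integers, and let $\ell_v$ run over a set $\mathcal A_v$ of at least $J$ primes, all at most $\sqrt Q$. Suppose that the $\mathcal A_v$ are pairwise disjoint and that $Q^*=(2Q)^{2|\mathcal P|}\le D$. Then
\begin{equation}
\E_x\big(\E_\ell\,\rho_\ell(x)-1\big)^2\ll_{|M|}\frac{Q^*}D+\frac1J\prod_{\chi\in\mathcal P}\Big(1+\frac1{\sigma_\chi}\Big).
\end{equation}
\end{lemma}

\section{Proof of the Lemmas}

\emph{Proof of Lemma \ref{L1}.} We may assume $Hn\le T$. If $|g|\le1$, then shifting $t$ by $hn_s$ for $1\le h\le H$ gives
\[
\E_tf_s(t)g(t)=\E_tf_s(t)\,\E_hg(t+hn_s)+O(Hn/T).
\]
Hence by Cauchy's inequality
\[
|\E_tf_s(t)g(t)|^2\le\E_{h,h'}\big|\E_t\,g(t+hn_s)\overline{g(t+h'n_s)}\big|+O(Hn/T).
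\]
The operation performed on $g$ preserves products and periods. We may therefore remove $f_s,\dots,f_1$ in turn, and obtain
\begin{equation}\label{diff}
\big|\E_tf_0(t)\cdots f_s(t)\big|^{2^s}\le\E_{h_1,h_1',\dots,h_s,h_s'}\big|\E_t\,f^*(t)\big|+O_s(Hn/T).
\end{equation}
Here $f^*$ is obtained from $f_0$ by the $s$ operations $g(t)\mapsto g(t+h_in_i)\overline{g(t+h_i'n_i)}$. It has period $q$, so with an error $O(q/T)$ we may take the mean over $t$ modulo $q$. This mean is a product of means modulo the primes $p\mid q$.

Apart from at most $2^s$ values of $t$, the summand modulo $p$ is
\[
e\Big(\frac{a'}p\sum_{y\in\mathbb F_p}m_y\,\overline{\ell(t+y)+b}\Big),\qquad
\sum_ym_yz^y=\prod_{i=1}^s\big(z^{h_in_i}-z^{h_i'n_i}\big)\ \text{ in }\ \mathbb F_p[z]/(z^p-1),
\]
where $p\nmid a'$. Suppose that $p>s$ and $p\nmid\prod(h_i-h_i')$. Then each factor in the last product has a simple zero at $z=1$. Since $z^p-1=(z-1)^p$, some $m_y$ is non-zero, and Weil's bound shows that the mean modulo $p$ is $O_s(p^{-1/2})$. Estimating trivially at the other primes, we see that the mean modulo $q$ is
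\[
\ll q^{-1/2+\epsilon}\prod_{i=1}^s(q,h_i-h_i')^{1/2}.
\]
The terms with some $h_i=h_i'$ contribute trivially $O(s/H)$ to \eqref{diff}. Over the remaining terms each factor $(q,h_i-h_i')^{1/2}$ has average $O(\tau(q))$. The lemma follows.

\medskip
\emph{Proof of Lemma \ref{L2}.} For distinct $i,j\le u$ we have $w_{ij}=\ell_id_j(t)-\ell_jd_i(t)$ and $(\ell_i,d_i(t))=1$, so that $(d_i(t),w_{ij})=(d_i(t),d_j(t))$. Hence the $d_i(t)$ are pairwise coprime if and only if $(d_i(t),W_i)=1$ for all $i\le u$. This amounts to one condition on $t$ modulo $p$ for each $p\mid W$.

Suppose that these conditions hold. For $i\le u$ we have $\ell_i^{u-1}\prod_{j\ne i}d_j(t)\equiv W_i\pmod{d_i(t)}$. By reciprocity, the $i$th term in the phase of $K$ is therefore
\begin{equation}\label{recip}
c_i\ell_i^{u-1}\frac{\overline{W_i}}{d_i(t)}\equiv\frac{c_i\ell_i^{u-1}}{W_id_i(t)}-c_i\ell_i^{u-1}\frac{\overline{d_i(t)}}{W_i}\pmod1.
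\end{equation}
The terms with $i>u$ already have the fixed denominators $d_i$. All the fixed denominators divide $W$, and we split these fractions into fractions with prime power denominators by the Chinese remainder theorem. Let $f_p(t)$ be the exponential of the sum of the parts belonging to $p$ if the condition at $p$ holds, and $0$ otherwise. This proves \eqref{line}.

The prime $q$ divides $W_1$ and $W_2$, but neither $V$ nor any other $W_i$. Let $\theta\equiv\ell_2\overline{\ell_1}\pmod q$. Then $d_2(t)\equiv\theta d_1(t)$, so the condition at $q$ is $q\nmid d_1(t)$. Also $w_{2j}\equiv\theta w_{1j}$ for $3\le j\le u$, and $w_{21}/q=-w_{12}/q$. Thus $W_2/q\equiv-\theta^{u-2}W_1/q\pmod q$. The parts of \eqref{recip} belonging to $q$, for $i=1$ and $i=2$, now add up to
\[
(c_2-c_1)\,\ell_1^{u-1}\,\frac{\overline{d_1(t)\,W_1/q}}q,
\]
as required.

\medskip
\emph{Proof of Lemma \ref{L3}.} On expanding, both $\rho_\ell$ and $\rho_\ell\rho_{\ell'}$ are non-negative combinations of indicator functions of residue classes of $x$, to moduli at most $Q^*$. Their means over $x$ are thus $1+O(Q^*/D)$ times their means over a complete period. In a complete mean, conditions at different primes are independent.

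Each condition $q\mid w_\chi$ has density $1/q$, since $q$ divides no $\ell_v$. So $\rho_\ell$ has complete mean $1$, and $\rho_\ell\rho_{\ell'}$ has complete mean at most $\prod(1+1/\sigma_\chi)$.

Suppose that $\ell_v\ne\ell_v'$ for every $v$. This holds for all but a proportion $O(1/J)$ of the pairs $\ell,\ell'$. By unique factorization and the disjointness of the $\mathcal A_v$, we then have $0<|\ell_v\ell'_{v'}-\ell_{v'}\ell'_v|<Q$ for $v\ne v'$. The two linear forms $w_\chi$ belonging to $\ell$ and $\ell'$ are therefore independent modulo every $q\in\mathcal Q_\chi$. Hence $\rho_\ell\rho_{\ell'}$ has complete mean exactly $1$. The lemma follows on expanding the square.

\section{Proof of Theorem \ref{T4}: Unequal Ranges}

Put $X=D_1$ and $\gamma=1/(12r^3)$, and let $P\mathcal B$ be the sum in \eqref{klo}. We must show that $\mathcal B\ll X^\epsilon D_2^{-\eta}$, and we may assume that $D_2$ is large. Write $d_*=(d_3,\dots,d_r)$, and let $d_2'\sim D_2$. By Cauchy's inequality,
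\begin{equation}\label{cs1}
|\mathcal B|^2\le\E_{d_*,d_2,d_2'}\big|\E_{d_1}K(d_1,d_2,d_*)\overline{K(d_1,d_2',d_*)}\big|.
\end{equation}

In this section we suppose that $D_2\le X^{1-\gamma}$. Since $\sum_i\overline{d/d_i}/d_i\equiv1/d\pmod1$, we have for pairwise coprime $d_i$
\begin{equation}\label{onevar}
K(d_1,\dots,d_r)=e\Big(\frac{c_1}d\Big)\prod_{i\ge2}e\Big((c_i-c_1)\frac{\overline{d/d_i}}{d_i}\Big).
\end{equation}
As a function of $d_1$, the $i$th factor has period $d_i$, as does the condition $(d_1,d_i)=1$.

Let $q$ be the product of the primes $p\,\|\,d_2$ that do not divide $d_2'(c_1-c_2)$. Then $d_2=qyg$, where $y$ is squarefull and $g\mid d_2'(c_1-c_2)$. For given $d_2'$, the proportion of $d_2$ with $q<D_2^{1/2}$ is therefore
\[
\ll\sum_{g\mid d_2'(c_1-c_2)}\ \sum_{\substack{y>D_2^{1/2}/g\\ y\text{ squarefull}}}\frac1{yg}\ll X^\epsilon D_2^{-1/4}.
\]

Suppose now that $q\ge D_2^{1/2}$. We may assume that $d_3,\dots,d_r$ are coprime to each other and to $d_2d_2'$, since the terms vanish otherwise. Let $T=\lfloor X^{1-\gamma/2}\rfloor$ and $H=\lfloor X^{\gamma/4}\rfloor$. In the inner mean of \eqref{cs1}, replace $d_1$ by $d_1+t$ and average over $1\le t\le T$. This introduces an error $O(T/X)$. As $t$ varies, the two factors of the form $e(\pm c_1/d)$ change by
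\[
\ll|c_1|P^{-1}T/X\ll X^{-\gamma/4}.
\]
By \eqref{onevar}, what remains is a product of the kind in Lemma \ref{L1}, with $s=r$, $\ell=1$, and periods $d_2/q,d_2',d_3,\dots,d_r$. These are coprime to $q$ and less than $2X^{1-\gamma}$. The mean over $t$ is thus
\[
\ll(X^{-\gamma/4}+D_2^{-1/6})^{2^{-r}}.
\]
We conclude that $|\mathcal B|^2\ll X^\epsilon D_2^{-\gamma2^{-r-2}}$, which suffices since $\gamma2^{-r-3}\ge\eta$.

\section{Proof of Theorem \ref{T4}: Nearly Equal Ranges}

We now suppose that $D_2>X^{1-\gamma}$. Put $D_{r+1}=D_1$ and $D_{r+2}=D_2$, and let $x_v\sim D_v$ for $1\le v\le r+2$. A second use of Cauchy's inequality in \eqref{cs1} gives $|\mathcal B|^4\le\E_xF(x)$, where $x_*=(x_3,\dots,x_r)$ and
\[
F(x)=K(x_1,x_2,x_*)\,\overline{K(x_{r+1},x_2,x_*)}\;\overline{K(x_1,x_{r+2},x_*)}\,K(x_{r+1},x_{r+2},x_*).
\]

Let $u\ge2$ be the least index such that either $u=r$, or $u<r$ and $D_{u+1}\le D_uX^{-\gamma}$. Then $D_u\ge X^{1-(r-1)\gamma}$. The variables with indices in
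\[
M=\{1,\dots,u\}\cup\{r+1,r+2\}
\]
will move along lines, and the others will stay fixed. We take
\begin{equation}
L=X^{\gamma/5},\qquad Q=X^{2r\gamma},\qquad T=\lfloor D_uL^{-2}\rfloor,\qquad s=\binom{r+2}2+1.
\end{equation}

By the prime number theorem we can choose, for $v\in M$, pairwise disjoint sets $\mathcal A_v$, each consisting of $\gg L/\log X$ primes
\[
\ell_v\sim8^vLD_v/D_u.
\]
We put $\ell_v=0$ for $v\notin M$. The ratios $\ell_v/x_v$ are separated by the factors $8^v$, so for $\chi=\{v,v'\}\in\mathcal P$ we have
\begin{equation}\label{wsize}
|w_\chi|=x_vx_{v'}\Big|\frac{\ell_v}{x_v}-\frac{\ell_{v'}}{x_{v'}}\Big|\asymp\frac{LD_vD_{v'}}{D_u}\ll QD_uL^{-9}.
\end{equation}
We also choose pairwise disjoint sets $\mathcal Q_\chi$ of primes in $[Q,2Q)$, none dividing $c_1-c_2$, with $\sigma_\chi\gg1/\log X$. Then $\rho_\ell(x)\ll X^\epsilon$, because $w_\chi$ is non-zero.

We have $\ell_v\ll\sqrt Q\,L^{-4}$. Since $|\mathcal P|\le\binom{r+2}2\le3r^2/2$, we also have $Q^*\ll X^{1/2}$. Lemma \ref{L3} and Cauchy's inequality therefore give
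\[
\E_xF(x)=\E_\ell\E_x\,\rho_\ell(x)F(x)+O(X^\epsilon L^{-1/2}).
\]
For $1\le t\le T$ we have $t\ell_v\ll D_v/L$. Translating the range of $x$ by $t\ell$ thus changes a proportion $O(1/L)$ of its points. As $\rho_\ell(x+t\ell)=\rho_\ell(x)$, we obtain
\begin{equation}\label{lines}
\E_xF(x)=\E_\ell\E_x\,\rho_\ell(x)\,\E_{1\le t\le T}F(x+t\ell)+O(X^\epsilon L^{-1/2}).
\end{equation}

Fix $\ell$, and put $Y=L^{1/s}$. We call $x$ \emph{good} if the following hold:
\begin{itemize}
\item[(i)] $\ell_v\nmid x_v$ for all $v\in M$;
\item[(ii)] $q^2\nmid w_\chi$ for all $\chi\in\mathcal P$ and $q\in\mathcal Q_\chi$;
\item[(iii)] $(w_\chi,w_{\chi'})\le Y$ for $\chi\ne\chi'$, and $(w_\chi,x_j)\le Y$ for all $\chi$ and all $j\notin M$.
\end{itemize}
Condition (i) fails for a proportion $O(1/L)$ of the $x$, and (ii) for a proportion $O(1/Q)$.

For (iii), let $z$ denote $w_{\chi'}$ or $x_j$. We can write $\chi=\{v,v'\}$, in some order, so that $z$ does not involve $x_v$. Fix every variable except $x_v$, with $\ell_{v'}\nmid x_{v'}$. Then $\ell_{v'}\nmid w_\chi$. So for each divisor $g$ of $z$, the condition $g\mid w_\chi$ confines $x_v$ to at most one class modulo $g$. The proportion of $x_v$ with $(w_\chi,z)>Y$ is therefore at most $\tau(|z|)(1/Y+1/D_v)$. Altogether the $x$ that are not good contribute $O(X^\epsilon/Y)$ to \eqref{lines}.

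Now let $x$ be good, with $\rho_\ell(x)\ne0$. We may assume that the fixed variables are pairwise coprime, since otherwise $F$ vanishes on the line. For each $\chi$ choose $q_\chi\in\mathcal Q_\chi$ dividing $w_\chi$, and let $q=q_{\{1,2\}}$. By (ii) and (iii), each $q_\chi$ divides
\[
W=\prod_{\chi\in\mathcal P}|w_\chi|\prod_{j\notin M}x_j
\]
exactly once.

Apply Lemma \ref{L2} to each of the four factors of $F(x+t\ell)$. The four moduli all divide $W$, and only the first is divisible by $q$. By \eqref{wsize} we have $\ell_v/|w_{\{v,v'\}}|\asymp1/D_{v'}$. Hence each term in the first exponential of \eqref{line} is $\ll|c_i|/P\le D_2^\eta\le L^{1/2}$, and it changes by $O(L^{-1/2})$ for $0\le t\le T$. It follows that
\begin{equation}\label{prod}
F(x+t\ell)=\xi f_0(t)\prod_{p\mid W,\ p\ne q}f_p(t)+O(L^{-1/2}).
\end{equation}
Here $|\xi|=1$ and $\xi$ is independent of $t$. The function $f_0$ is as in Lemma \ref{L1}, with modulus $q$. Each $f_p$ is bounded by $1$ and has period $p^b$, where $p^b\,\|\,W$.

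Next we group the primes. The number $W/q$ is the product of the integers
\[
|w_\chi|/q_\chi\quad(\chi\in\mathcal P),\qquad x_j\quad(j\notin M),\qquad\prod_{\chi\ne\{1,2\}}q_\chi.
\]
There are at most $s$ of these. We call them $m_1,\dots,m_s$, adding $1$'s if necessary. They are all $O(D_uL^{-5})$, by \eqref{wsize}, the choice of $u$, and the bound $Q^*\ll X^{1/2}$ respectively. Any two of them have greatest common divisor at most $Y$.

Assign each prime $p\mid W/q$ to an index $i$ for which $m_i$ contains the highest power of $p$. Let $n_i$ be the product of the prime powers $p^b\,\|\,W$ whose primes are assigned to $i$. Then $n_i$ divides $m_i\prod_{j\ne i}(m_i,m_j)$, so
\[
n_i\le m_iY^s\ll D_uL^{-4}\ll TL^{-2}.
\]
The product over $p$ in \eqref{prod} is thus a product of $s$ functions with periods $n_1,\dots,n_s$ coprime to $q$. Lemma \ref{L1} with $H=\lfloor L\rfloor$ gives
\[
\E_{1\le t\le T}F(x+t\ell)\ll L^{-2^{-s}}.
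\]

Returning to \eqref{lines}, we have $|\mathcal B|^4\ll X^\epsilon L^{-2^{-s}}$. The exponent of $X$ saved in $\mathcal B$ is $2^{-s}/(240r^3)$, which is at least $2^{-5r^2}$. This completes the proof of Theorem \ref{T4}.

\section{Proof of Theorems \ref{T3} and \ref{T1}}

Let $E(d_1,\dots,d_r)$ be the number of $n\le N$ with $d_i\mid n+j_i$ for all $i$, minus $N$ times the density of such $n$. Then $|E|\le1$, and the error in \eqref{gen} is $\sum\lambda_1(d_1)\cdots\lambda_r(d_r)E(d_1,\dots,d_r)$. By the divisor bound it is enough to show that this is $O(X^{1-2\delta+\epsilon})$ when $|\lambda_i|\le1$ and $X$ is large.

Let $\Delta=\prod_{i<l}|j_i-j_l|$. Write $d_i=g_im_i$, where $g_i$ is composed of primes dividing $\Delta$ and $(m_i,\Delta)=1$. The number of possible $g_i$ is at most
\[
X^\epsilon\prod_{p\mid\Delta}(1-p^{-\epsilon})^{-1}\ll X^{2\epsilon}.
\]
We may therefore fix the $g_i$, and restrict to $m_i\sim M_i$, where $M_i$ is a power of $2$ with $g_iM_i\le D_i$.

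If $M_1\cdots M_r\le X^{1-2\delta}$, the trivial bound suffices. Otherwise $g_1\cdots g_r<X^{2\delta}$, and the second largest of the $M_i$ is at least
\begin{equation}\label{second}
X^{(\kappa-2\delta)/(r-1)}\ge X^{\kappa/r}.
\end{equation}

If the conditions $g_i\mid n+j_i$ are incompatible, then $E=0$. Otherwise they are equivalent to one condition $m_0\mid n+j_0$, where $m_0<X^{2\delta}$ is the least common multiple of the $g_i$ and $0\le j_0<m_0$. The full system is then soluble if and only if $m_1,\dots,m_r$ are pairwise coprime. In that case, with $m=m_0m_1\cdots m_r$, we have
\[
E=\Big\{\sum_{i=0}^rj_i\frac{\overline{m/m_i}}{m_i}\Big\}-\Big\{\sum_{i=0}^r(N+j_i)\frac{\overline{m/m_i}}{m_i}\Big\}.
\]

Apply \eqref{vaaler} to both terms, with $H=\lfloor X^{2\delta}\rfloor$. The terms with $h=0$ contribute $O(X/H)$. Each other $h$ gives sums of the form \eqref{klo} in the $r+1$ variables $m_0,\dots,m_r$, with $c_i=hj_i$ or $c_i=h(N+j_i)$. For the variable $m_0$ we take the range $M_0=m_0$ and a coefficient supported at the single point $m_0$.

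We check the hypotheses of Theorem \ref{T4}, in which now $\eta=2^{-5(r+1)^2}$. The product $P$ of the ranges satisfies $X^{1-2\delta}<P\le X$. By \eqref{second}, $M_0$ is not one of the two longest ranges, so the two corresponding $c_i$ are distinct. Finally $|c_i|\le2HX\le PX^{5\delta}$, and $5\delta\le\kappa\eta/r$. Each of these sums is therefore $O(X^{1-5\delta+\epsilon})$. Summing over $h$ proves Theorem \ref{T3}.

To deduce Theorem \ref{T1}, we multiply out to obtain
\[
\Lambda_R(n)^a=\sum_{d\mid n,\ d\le R^a}\lambda(d),\qquad|\lambda(d)|\le(\tau(d)\log R)^a.
\]
Take $X=N+R^k$ and $D_i=R^{a_i}$. Since $r\ge2$, we have $D_i\le R^{k-1}\le X^{1-1/k}$, and Theorem \ref{T3} applies with $\kappa=1/k$.

\section{Moments of $\Lambda_R(n)$}

With a single shift the saving comes from the M\"obius function. Let $2\le R\le N$, and put $g(x)=\{x\}/x$. Writing $D$ for the least common multiple of $d_1,\dots,d_k$, we have
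\begin{equation}\label{U}
\sum_{n\le N}\Lambda_R(n)^k=N(T_k-U),\qquad
U=\sum_{d_1,\dots,d_k}\frac{g(N/D)}D\prod_{i=1}^k\mu(d_i)\log_+\frac R{d_i}.
\end{equation}
Let $Z=\exp((\log\log N)^3)$, and let $Y$ be a sufficiently large fixed power of $\log N$. The letter $C$ will denote constants depending only on $k$.

The sum of $1/D$ over squarefree $d_i\le R$ is $O(\log^CN)$, and $0\le g(x)\le\min(1,1/x)$. So, with an error $O(\log^{-A}N)$, we may replace $g$ by $g_Y(x)=[x<Y]g(x)$. This function has total variation $O(\log Y)$.

We use the decomposition of \cite{GY1}. For each non-empty $\chi\subseteq\{1,\dots,k\}$, let $a_\chi$ be the product of the primes that divide exactly those $d_i$ with $i\in\chi$. The $a_\chi$ are squarefree and pairwise coprime, and
\[
D=\prod_\chi a_\chi,\qquad\prod_i\mu(d_i)=\prod_\chi\mu(a_\chi)^{|\chi|}.
\]

Let $|\chi|$ be odd, and fix the other variables, with product $D'$. The sum over $a_\chi>Z$ is a sum of $\mu(a_\chi)/a_\chi$, over $a_\chi$ coprime to $D'$, against a function whose maximum and total variation are $O(\log^{k+1}N)$. By \eqref{pnt1} and partial summation, it is
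\[
\ll4^{\omega(D')}e^{-c\sqrt{\log Z}}\log^{k+1}N.
\]
We divide by $D'$ and sum over the other variables, which costs a factor $\log^CN$. The result is $O(\log^{-A}N)$. Treating the odd sets one at a time, we conclude that with this error we may replace $g$ by $g_Y$ in $U$ and also impose
\begin{equation}\label{small}
a_\chi\le Z\quad\text{whenever $|\chi|$ is odd.}
\end{equation}

Under \eqref{small} we have
\[
D^2\le d_1\cdots d_k\prod_ia_{\{i\}}\le(RZ)^k.
\]
If $R\le N^{2/k-\epsilon}$, this gives $N/D\ge Y$, so no terms remain. This proves \eqref{mom}.

\section{Evaluation of the Third Moment}

Let $k=3$. By \cite[Theorem 6.1]{GY1}, applied with $\lceil R^3\rceil$ in place of $N$,
\begin{equation}\label{T3val}
T_3=\frac34\log^2R+O\big(\log N(\log\log N)^{18}\big).
\end{equation}
Put $\Xi=\log(R^3/N^2)$. We first suppose that $R\le N/Z^4$, and show that
\begin{equation}\label{Uval}
U=-\frac14\max(\Xi,0)^2+O(\log N).
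\end{equation}

We rename the variables of the last section so that
\[
d_1=a_1a_4b_2b_3,\qquad d_2=a_2a_4b_1b_3,\qquad d_3=a_3a_4b_1b_2,
\]
and put $a=a_1a_2a_3a_4$ and $b=b_1b_2b_3$. Then
\begin{equation}\label{Uab}
U=\sum_{a_1,\dots,a_4\le Z}\frac{\mu(a)}a\sum_{\substack{b_1,b_2,b_3\\(b,a)=1}}\frac{\mu^2(b)}b\,G(b_1,b_2,b_3)+O(\log^{-A}N),
\end{equation}
where $G=g_Y(N/(ab))\prod_i\log_+(R/d_i)$. We regard $G$ as a function of positive real $b_i$. On its support,
\[
b_1=\frac{ab}{d_1a_2a_3}\ge\frac N{YRZ^2}\ge Z,
\]
and likewise for $b_2$ and $b_3$. So all the $b_i$ lie in $[Z,R]$. In each variable, $G$ has maximum and total variation $O(\log^4N)$.

We replace the inner sum by an integral. Write
\[
[(b,a)=1]\,\mu^2(b)=\sum_{m_1\mid b_1,\ m_2\mid b_2,\ m_3\mid b_3}h_a(m_1,m_2,m_3).
\]
The Dirichlet series of $h_a$ has Euler factors $(1+[p\nmid a]\sum_ip^{-s_i})\prod_i(1-p^{-s_i})$. Hence
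\[
\sum\frac{|h_a(m_1,m_2,m_3)|}{(m_1m_2m_3)^{3/4}}\ll8^{\omega(a)},\qquad
\sum\frac{h_a(m_1,m_2,m_3)}{m_1m_2m_3}=\mathfrak g(a),
\]
where
\[
\mathfrak g(a)=\prod_p\Big(1-\frac1p\Big)^3\Big(1+\frac{3[p\nmid a]}p\Big).
\]
If $f$ is supported in $[Z,R]$, with maximum and total variation at most $V$, then
\[
\sum_{m\mid n}\frac{f(n)}n=\frac1m\int f(x)\frac{dx}x+O\big(Vm^{-3/4}Z^{-1/4}\log N\big).
\]
Indeed, the error is $O(V/Z)$ by partial summation, and for $m>Z$ both terms are $O(Vm^{-1}\log N)$. Applying this to each $b_i$ in turn, we find that the inner sum in \eqref{Uab} is
\[
\mathfrak g(a)\iiint G\,\frac{db_1\,db_2\,db_3}{b_1b_2b_3}+O\big(8^{\omega(a)}Z^{-1/4}\log^7N\big).
\]
The error here is negligible in \eqref{Uab}.

In the integral put $z_i=\log(R/d_i)$, which gives a factor $1/2$. Let $z=z_1+z_2+z_3$. Since $(ab)^2=d_1d_2d_3\,a_1a_2a_3/a_4$, we have
\[
\frac N{ab}=e^{(z-\xi)/2},\qquad\xi=\Xi+\log\frac{a_1a_2a_3}{a_4}.
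\]
The integral of $z_1z_2z_3$ over $z_i\ge0$ with given sum $z$ is $z^5/5!$. We may also change $g_Y$ back to $g$, with an error $O(Y^{-1}\log^5N)$ in the integral. We obtain
\begin{equation}\label{UPsi}
U=\sum_{a_1,\dots,a_4\le Z}\frac{\mu(a)\mathfrak g(a)}a\Psi(\xi)+O(\log^{-A}N),\qquad
\Psi(\xi)=\frac1{2\cdot5!}\int_0^\infty z^5g\big(e^{(z-\xi)/2}\big)\,dz.
\end{equation}
For $\xi\le0$ we have $\Psi(\xi)\ll1$. Since $g(x)=1$ for $x<1$, we have for $\xi\ge0$
\begin{equation}\label{poly}
\Psi(\xi)=\frac{\xi^6}{2\cdot6!}+\frac1{2\cdot5!}\int_0^\infty(\xi+v)^5g(e^{v/2})\,dv.
\end{equation}
The right side is a polynomial in $\xi$ with leading term $\xi^6/(2\cdot6!)$.

If $\Xi\le\log Z$, then trivially $U\ll\log^{10}Z\ll\log N$, and \eqref{Uval} holds. If $\Xi>\log Z$, then $\xi>0$ in every term of \eqref{UPsi}, and Taylor's formula gives
\begin{equation}\label{taylor}
U=\sum_{l=0}^6\frac{\Psi^{(l)}(\Xi)}{l!}M_l+O(\log^{-A}N),\qquad
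M_l=\sum_{a_1,\dots,a_4\le Z}\frac{\mu(a)\mathfrak g(a)}a\log^l\frac{a_1a_2a_3}{a_4}.
\end{equation}

To evaluate $M_l$, consider
\[
\mathcal D(s_1,\dots,s_4)=\sum_{a_1,\dots,a_4}\frac{\mu(a)\mathfrak g(a)}{a\,a_1^{s_1}\cdots a_4^{s_4}}
=\mathfrak g(1)\prod_p\Big(1-\frac{p^{-s_1}+\dots+p^{-s_4}}{p+3}\Big).
\]
We have $\mathcal D=\mathcal H(s_1,\dots,s_4)\prod_i\zeta(1+s_i)^{-1}$, where the Dirichlet series $\mathcal H$ converges absolutely for $\operatorname{Re}s_i\ge-1/4$. Moreover
\[
\mathcal H(0,0,0,0)=\prod_p\Big(1-\frac1p\Big)^3\,\frac{p+3}p\cdot\frac{p-1}{p+3}\Big(1-\frac1p\Big)^{-4}=1.
\]
Write the coefficients of $\mathcal D$ as the convolution of those of $\mathcal H$ with $\mu(a_i)/a_i$ in each variable. The coefficients of $\mathcal H$ with an index above $\sqrt Z$ make a negligible contribution to $M_l$, and for the others we use \eqref{pnt2}. This gives
\[
M_l=\frac{d^l}{ds^l}\mathcal D(-s,-s,-s,s)\Big|_{s=0}+O(\log^{-A-6}N).
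\]
Now $\mathcal D(-s,-s,-s,s)=-s^4+O(s^5)$. By \eqref{poly} and \eqref{taylor},
\[
U=-\Psi^{(4)}(\Xi)+O(\log N)=-\frac{\Xi^2}4+O(\log N).
\]
This proves \eqref{Uval}. With \eqref{U} and \eqref{T3val} it gives \eqref{cube} for $R\le N/Z^4$.

Finally, let $N/Z^4<R\le N$. If $1<n\le N$ and $n$ is not a prime power, then $\sum_{d\mid n}\mu(d)\log(R/d)=0$. Passing to complementary divisors, we get
\[
|\Lambda_R(n)|=\Big|\sum_{d\mid n,\ d>R}\mu(d)\log\frac dR\Big|\le4\log Z\sum_{m\mid n,\ m\le Z^4}1.
\]
The cube of the last sum has average at most $\sum_{m_i\le Z^4}1/\operatorname{lcm}(m_1,m_2,m_3)\ll\log^7Z$. These $n$ therefore contribute $O(N\log^{10}Z)$. On the prime powers we have $\Lambda_R(p^l)=\min(\log p,\log R)$. By the prime number theorem they contribute, together with $n=1$,
\[
N\log^2N+O(N\log N\log Z).
\]
The main term of \eqref{cube} has this same form in the present range. This completes the proof of Theorem \ref{T2}.

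\section{Application to Primes}

We prove Theorem \ref{T5} with the multidimensional Selberg sieve, in the form given in \cite{Po}. Let $W$ be the product of the primes up to $\log\log\log N$. Lemma 4.1 of \cite{Po} states that, for fixed smooth compactly supported functions $F_i,G_i$ on $[0,\infty)$,
\begin{equation}\label{polym}
\begin{split}
&\sum_{d_i,d_i'}\ \prod_{i=1}^r\frac{\mu(d_i)\mu(d_i')}{\operatorname{lcm}(d_i,d_i')}F_i\Big(\frac{\log d_i}{\log N}\Big)G_i\Big(\frac{\log d_i'}{\log N}\Big)\\
&\qquad=\Big(\prod_{i=1}^r\int_0^\infty F_i'G_i'+o(1)\Big)\Big(\frac W{\phi(W)\log N}\Big)^r,
\end{split}
\end{equation}
where the sum is restricted so that $W$ and the $r$ least common multiples are pairwise coprime.

Take $\kappa=2^{-7(r+1)^2}$ in Theorem \ref{T3}, so that $\delta=2^{-13(r+1)^2}$. Let
\[
\Omega=\Big\{t\in\mathbb R^r:\ 0<t_i<\frac{1-\kappa}2,\quad t_1+\dots+t_r<\frac{1+\delta}2\Big\}.
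\]
This is a simplex with $r$ corners removed. Since $(\delta+\kappa)^r\le4\kappa^2\le\delta/2$, we have
\begin{equation}\label{vol}
2^rr!\operatorname{vol}\Omega\ge(1+\delta)^r-r(\delta+\kappa)^r\ge1+\delta.
\end{equation}

Let $\Phi(t)=\sum_\alpha\prod_i\Phi_{\alpha i}(t_i)$ be a non-zero finite sum of products of non-negative smooth functions, each product being supported in a closed box inside $\Omega$. Put $F_{\alpha i}(x)=\int_x^\infty\Phi_{\alpha i}$, and define
\[
f_{\alpha i}(n)=[(n,W)=1]\sum_{d\mid n}\mu(d)F_{\alpha i}\Big(\frac{\log d}{\log N}\Big),\qquad
w(n)=\Big(\sum_\alpha\prod_{i=1}^rf_{\alpha i}(n+j_i)\Big)^2.
\]
If all the $n+j_i$ are primes exceeding $\sqrt N$, then $w(n)=(\int\Phi)^2$.

Let $t_\alpha\in\Omega$ be the upper corner of the box with index $\alpha$. The product $f_{\alpha i}f_{\beta i}$ is a divisor sum with coefficients $O(\tau(d)^3)$ and length $D_i=WN^{t_{\alpha i}+t_{\beta i}}$. For large $N$ we have $D_i\le N^{1-\kappa}$ and $D_1\cdots D_r\le N^{1+\delta}$. Theorem \ref{T3} with $X=N^{1+\delta}$ therefore applies to every term in the expansion of $w(n)$, with error $O(N^{1-\delta^2})$.

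For large $N$, every prime dividing a difference of the shifts divides $W$. The mean value of each term is thus $\prod_{p\mid W}(1-\nu_p(\bj)/p)$ times a sum of the form \eqref{polym}. Adding these, we find that
\[
\sum_{n\le N}w(n)=\Big(\gs(\bj)\int\Phi^2+o(1)\Big)\frac N{\log^rN}.
\]
Higher prime powers, and the $n\le\sqrt N$, are negligible. Hence
\[
\sum_{n\le N}\Lambda(n+j_1)\cdots\Lambda(n+j_r)\le\Big(\frac{\int\Phi^2}{(\int\Phi)^2}+o(1)\Big)\gs(\bj)N.
\]
As $\Phi$ approaches the indicator function of $\Omega$ in mean square, the ratio on the right tends to $1/\operatorname{vol}\Omega$. By \eqref{vol}, this proves Theorem \ref{T5}.

\end{document}
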